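\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\coker}{coker}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\begin{document}

\title{On 2-complexes over groups with 4-periodic cohomology}
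\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every quaternion group $Q_{4n}$ has Wall's D2 property. The same holds for every finite group with $4$-periodic cohomology, except possibly the groups $Q(8a;b,c)\times C_d$ with $a,b,c>1$ all odd. With no exceptions, we show that a group with $4$-periodic cohomology has a balanced presentation, and that its finite $2$-complexes are determined up to polarised homotopy by the Euler characteristic exactly when it has at most two one-dimensional quaternionic representations. The proof applies strong approximation to explicit families of presentations.
\end{abstract}

\maketitle

\section{Introduction}

A connected CW-complex $X$ is a \emph{D2 complex} if $H_i(\wt X)=0$ for $i>2$ and $H^3(X;M)=0$ for all local coefficients $M$. Wall \cite{Wa65} asked whether a finite D2 complex must have the homotopy type of a finite $2$-complex. If this holds whenever $\pi_1(X)\cong G$, then $G$ has the \emph{D2 property}. Counterexamples with infinite fundamental group were announced in 2026 \cite{OA26,BBMN26,Iv26}. Among finite groups, the main candidates since the work of Cohen \cite{Co77} have been the groups with $4$-periodic cohomology, and especially the quaternion groups
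\[ Q_{4n}=\langle x,y\mid yxy^{-1}=x^{-1},\ x^n=y^2\rangle .\]

Let $G$ be a finite group with $4$-periodic cohomology. A \emph{polarised} homotopy type over $G$ is a homotopy type together with an identification of its fundamental group with $G$. Extending work of Johnson \cite{Jo03}, Nicholson \cite{Ni19} gave a bijection $\Psi$ from the polarised homotopy types of finite D2 complexes over $G$ to the non-zero modules in a stable class $[P_G]$ of projective $\Z G$ modules. His main theorem says that these complexes are determined by their Euler characteristic if and only if $m_{\H}(G)\le 2$, where $m_{\H}(G)$ counts the simple factors of $\R G$ isomorphic to $\H$.

It remained to decide which of these complexes are $2$-complexes. For $m_{\H}(G)\le2$ this amounts to finding a balanced presentation, which was done in \cite{Ni19} outside two infinite families. For $m_{\H}(G)\ge3$ one needs many homotopically distinct presentations. Here the D2 property has, to our knowledge, been proved for three groups: $Q_{28}$ by Mannan--Popiel and Nicholson \cite{MP21,Ni19}, and $Q_{24}$ and $Q_{32}$ by Hofmann--Nicholson \cite{HN25}. The groups $Q_{36}$ and $Q_{40}$ were left open in \cite{HN25}.

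For pairwise coprime $a,b,c\ge1$ with $bc$ odd, Milnor's group $Q(8a;b,c)$ is $(C_b\times C_c)\rtimes Q_{8a}$, where $x$ inverts both cyclic factors and $y$ centralises $C_b$ and inverts $C_c$. If $a$ is odd, its isomorphism type is symmetric in $a,b,c$. We call a group \emph{exceptional} if it is $Q(8a;b,c)\times C_d$ with $a,b,c>1$ all odd and $d$ prime to $2abc$. The smallest such group has order $840$. Our main result is the following.

\begin{thmx}\label{thm:A}
Let $G$ have $4$-periodic cohomology and suppose $G$ is not exceptional. Then $G$ has the {\normalfont D2} property. Hence $\Psi$ is a bijection from the polarised homotopy types of finite $2$-complexes over $G$ to $[P_G]$.
\end{thmx}

For quaternion groups, the proof also gives a normal form.

\begin{corx}\label{cor:B}
For every $n\ge2$, the group $Q_{4n}$ has the {\normalfont D2} property. Moreover, there exists $l\ge1$ such that every balanced presentation of $Q_{4n}$ is homotopy equivalent to
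\[ \langle x,y,t\mid yxy^{-1}=x^{-1},\ xt^lx^{-1}=t^{l+1},\ yt^{l+1}y^{-1}t^{lm}=x^ny^{-2}\rangle \]
for some multiple $m$ of $2l+1$.
\end{corx}

This answers \cite[Question 8.12]{Ni19} and proves the D2 assertion conjectured in \cite[Section 1.1]{HN25}; we do not use the two-generator normal form also conjectured there. It also makes \cite[Theorems A and B]{Ni20} unconditional for $2$-complexes over non-exceptional groups with $4$-periodic cohomology. In particular, $Q_{4n}$ has homotopically distinct balanced presentations for every $n\ge6$, and their number grows faster than exponentially in $n$.

We have not decided the D2 property for the exceptional groups. The next theorem, however, includes them. Part (ii) strengthens \cite[Theorem A]{Ni19} from D2 complexes to $2$-complexes. Part (i) proves \cite[Conjecture 8.1]{Ni19} for period $4$ and answers \cite[Question 8.5]{Ni19}.

\begin{thmx}\label{thm:C}
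Let $G$ be any finite group with $4$-periodic cohomology. Then:
\begin{enumerate}[\normalfont(i)]
\item $G$ has a balanced presentation.
\item The Euler characteristic determines the polarised homotopy type of finite $2$-complexes over $G$ if and only if $m_{\H}(G)\le2$.
\end{enumerate}
\end{thmx}

Finally, we obtain the following, which in \cite[Corollary C]{Ni19} required both a balanced presentation and $m_{\H}(G)\le 2$.

\begin{corx}\label{cor:D}
A finite Poincar\'e $3$-complex whose fundamental group is finite and not exceptional is homotopy equivalent to a finite $3$-complex with one $3$-cell.
\end{corx}

\subsection{Varying a single relator}
Suppose one relator of a balanced presentation runs through an arithmetic progression in the relation module. We show in Theorem \ref{thm:move} that, under suitable local conditions, the associated projective module runs through a large part of a sphere in a Bruhat--Tits tree. Strong approximation then shows that all the required modules occur. This is a version of Kneser's method of neighbouring lattices \cite{Kn57}. The idea of obtaining new homotopy types over $Q_{4n}$ by changing one relator comes from \cite{MP21,HN25}.

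\subsection{Constructing presentations}
The difficulty is then to find such progressions in which every term presents $G$. We do this in Sections \ref{sec:quat} and \ref{sec:two}, using a generator $t$ subject to $xt^lx^{-1}=t^{l+1}$. Relations of this kind are a classical tool for building finite groups of deficiency zero; see \cite{Wam70,Al12}. Baumslag--Solitar relators and strong approximation also appear in \cite{HN26}, for different purposes. Section \ref{sec:final} treats the groups $P''_{48n}$ and completes the proofs.

\emph{From now on $G$ is a finite group with $4$-periodic cohomology, $\Lambda=\Z G$, and modules are left modules. Projective modules are finitely generated.}

\section{Algebraic 2-complexes and projective modules}\label{sec:prelim}

In this section we recall the map $\Psi$ and give two ways of comparing its values.

An \emph{algebraic $2$-complex} is a complex $E=(F_2\to F_1\to F_0)$ of finitely generated free $\Lambda$ modules with $H_0(E)\cong\Z$ and $H_1(E)=0$. Fix a periodic projective resolution of $\Z$ of period $4$, and hence a generator of $H^4(G;\Z)$. If $J=H_2(E)$, then $\Ext^1_\Lambda(J,\Z)\cong H^4(G;\Z)$, so this generator determines an extension
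\[ 0\to\Z\to\Psi(E)\to J\to0. \]

\begin{thm}[{\cite[Theorems 2.1, 4.1 and Proposition 4.12]{Ni19}}]\label{thm:Psi}
Taking cellular chains identifies the polarised homotopy types of finite {\normalfont D2} complexes over $G$ with the chain homotopy types of algebraic $2$-complexes. The map $\Psi$ is a bijection from these to the isomorphism classes of non-zero projective modules in one stable class $[P_G]$. It takes Euler characteristic to rank, and $\Psi(X\vee S^2)\cong\Psi(X)\oplus\Lambda$.
\end{thm}

Every non-zero projective $\Lambda$ module is the sum of a free module and a module of rank one \cite{Sw60}. So \emph{$G$ has the D2 property provided every rank one module in $[P_G]$ comes from a balanced presentation.}

\subsection{Modules of rank one}
Write $A=\Q G=\prod_iA_i$ with each $A_i$ simple. Let $\QQ$ be the set of $i$ for which $A_i$ is a totally definite quaternion algebra, and let $e$ be the central idempotent with $eA=\prod_{i\in\QQ}A_i$. Then $|G|e\in\Lambda$. A subscript $p$ denotes $p$-adic completion, and a subscript $(G)$ means that all integers prime to $|G|$ are inverted.

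A rank one projective module is isomorphic to a locally free lattice $P\subseteq A$, and one can arrange that $P_{(G)}=\Lambda_{(G)}$ \cite{Sw60}. Isomorphisms between such lattices are right multiplications by elements of $A^\times$. For a finite id\`ele $\eta=(\eta_p)\in\wh A^\times$, let $P\eta$ be the lattice with completions $P_p\eta_p$. A superscript $1$ denotes the kernel of the reduced norm $\nr$. We use two standard results \cite[Sections 49 and 51]{CR87}, \cite[Chapter III]{Vi80}.
\begin{itemize}
\item \emph{Strong approximation.} If $i\notin\QQ$, then $A_i^1$ is dense in $\wh A_i^1$. If $i\in\QQ$ and $A_i$ splits at a finite place $v$ of its centre, then $(A_i)_v^1A_i^1$ is dense in $\wh A_i^1$.
\item \emph{Fr\"ohlich's formula.} The lattices $\Lambda\xi$ and $\Lambda\xi'$ are stably isomorphic if and only if $\nr(\xi')\in\nr(\wh\Lambda^\times)\nr(\xi)\nr(A^\times)$, where $\wh\Lambda=\prod_p\Lambda_p$.
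\end{itemize}

For $I\subseteq\QQ$, write $P\sim_IP'$ if $P'\cong P\eta$ for some $\eta\in\wh A^1$ whose components indexed by $\QQ\setminus I$ are trivial. These $\eta$ form a normal subgroup of $\wh A^\times$, so $\sim_I$ is an equivalence relation on isomorphism classes.

\begin{lemma}\label{lem:sim}
The relation $\sim_\emptyset$ is isomorphism, and $\sim_\QQ$ is stable isomorphism.
\end{lemma}

\begin{proof}
The stabiliser of $P$ in $\wh A^1$ is open. If $\eta\in\wh A^1$ has trivial components at $\QQ$, strong approximation therefore gives $P\eta=P\gamma$ for some $\gamma\in A^1$. For the second claim, Fr\"ohlich's formula says that $\Lambda\xi$ and $\Lambda\xi'$ are stably isomorphic exactly when $\xi'$ can be changed within $\wh\Lambda^\times\xi'A^\times$ so that $\nr(\xi^{-1}\xi')=1$.
\end{proof}

\subsection{Relation modules}
Let $G=F/R$ with $F$ free of rank $\nu$, and let $M=R^{\ab}$ be the relation module, so that $0\to M\to\Lambda^\nu\to\Lambda\to\Z\to0$ is exact. A generating $\nu$-tuple of $M$ is a surjection $f:\Lambda^\nu\to M$. It defines an algebraic $2$-complex of Euler characteristic one, and so a rank one module $\Psi(f)\in[P_G]$. The relators of a balanced presentation give such a tuple, and the resulting complex is its cellular chain complex.

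Let $f,f'$ be two such surjections, with kernels $J,J'$, and put $P=\Psi(f)$. Note that $J\otimes\Q\cong A/\Q$ has no trivial summand. So for $p\nmid|G|$ there is a canonical splitting $P_p=\Z_p\oplus J_p$.

\begin{lemma}\label{lem:compare}
Suppose $f'=f\theta$ with $\theta\in\GL_\nu(\Lambda_{(G)})$. Then $\Psi(f')$ is isomorphic to the lattice $L\subseteq P\otimes\Q$ with $L_p=P_p$ for $p\mid|G|$, and $L_p=\Z_p\oplus\theta(J'_p)$ for $p\nmid|G|$.
\end{lemma}

\begin{proof}
The map $\theta$ extends by the identity to an isomorphism of the localised algebraic $2$-complexes. So $\theta:J'_{(G)}\to J_{(G)}$ respects the extension classes, and lifts to an isomorphism $\Psi(f')_{(G)}\to P_{(G)}$ which is the identity on $\Z_{(G)}$. Take $L$ to be the image of $\Psi(f')$.
\end{proof}

\begin{lemma}\label{lem:approx}
If $f'=f+|G|^2(1-e)\phi$ for some $\phi:\Lambda^\nu\to M$, then $\Psi(f')\cong\Psi(f)$.
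\end{lemma}

\begin{proof}
Write $\phi=f\psi$ and put $\theta=1+|G|^2(1-e)\psi$. This is a matrix over $\Lambda$ with $f'=f\theta$, $e\theta=e$ and $\theta\equiv1$ mod $|G|$. Since $|G|$ lies in the Jacobson radical of $\Lambda_{(G)}$, the matrix $\theta$ is invertible over $\Lambda_{(G)}$ and can be diagonalised there by Gaussian elimination. The product $\xi\in\Lambda_{(G)}^\times$ of the pivots satisfies $e\xi=e$ and $\nr(\xi)=\nr(\theta)$.

Embed $P$ in $A$ with $P_{(G)}=\Lambda_{(G)}$, and let $L\subseteq P$ be given by Lemma \ref{lem:compare}. For $p\mid|G|$, and for almost all other $p$, we have $L_p\xi^{-1}=P_p$. At each remaining prime, write $P_p=\Lambda_p\pi$ and $L_p=\Lambda_p\gamma\pi$ with $\gamma\in\Lambda_p$ and $e\gamma=e$. The snake lemma gives
\[ \Lambda_p/\Lambda_p\gamma\cong J_p/\theta(J'_p)\cong\coker(\theta)_p. \]
As $\Lambda_p$ is a product of matrix rings over discrete valuation rings, $\nr(\gamma)$ and $\nr(\theta)$ agree up to a unit. Multiplying $\gamma$ on the left by a unit, we may assume they are equal. Then $L_p\xi^{-1}=P_p\eta_p$, where $\eta_p=\pi^{-1}\gamma\pi\xi^{-1}$ has $\nr(\eta_p)=1$ and $e\eta_p=e$. Hence $L\sim_\emptyset P$, and Lemma \ref{lem:sim} applies.
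\end{proof}

We will compute quotients of $M$ using derivations.

\begin{lemma}\label{lem:der}
Let $S\subseteq R$, let $\Gamma=F/\langle\!\langle S\rangle\!\rangle$ and let $N=M/\Lambda S$. For every $\Lambda[1/|G|]$ module $V$, restriction of derivations is a natural isomorphism $H^1(\Gamma;V)\cong\Hom_\Lambda(N,V)$.
\end{lemma}

\begin{proof}
The module $N$ is the abelianisation of $\ker(\Gamma\to G)$. Apply the inflation-restriction sequence, in which $H^1(G;V)=H^2(G;V)=0$.
\end{proof}

Write $\Lambda[1/|G|]=\prod_i\OO_i$ with $\OO_i\subseteq A_i$. If $i\in\QQ$ and $g\in G$ has non-trivial image in the division algebra $A_i$, then $g-1$ is a unit of $\OO_i$.

\section{Varying a single relator}\label{sec:move}

The purpose of this section is to prove Theorem \ref{thm:move}, which is the algebraic half of the argument.

If $p\equiv1$ mod $|G|$, then $\Lambda_p$ is a product of matrix rings over $\Z_p$, which we call \emph{blocks}. A block \emph{belongs to} $I\subseteq\QQ$ if it lies in $A_i\otimes\Q_p$ for some $i\in I$. For a block $B$ and a module $N$, put $N_B=B\otimes_\Lambda N$. Fix distinct primes $p_i\equiv1$ mod $|G|$ for $i\in\QQ$, and for each $i$ fix a block $B_i\cong M_2(\Z_{p_i})$ of $\Lambda_{p_i}$ lying in $A_i\otimes\Q_{p_i}$.

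\begin{thm}\label{thm:move}
There exists $k\ge1$, depending only on $G$ and the $B_i$, with the following property. Let $I,I'\subseteq\QQ$ and $r_1,\dots,r_\nu,s\in M$. Put
\[ N=M/(\Lambda r_1+\dots+\Lambda r_{\nu-1}),\qquad f_j=(r_1,\dots,r_{\nu-1},r_\nu+js), \]
and suppose that:
\begin{enumerate}[\normalfont(a)]
\item $f_j$ generates $M$ for every integer $j\ge0$.
\item $e(N\otimes\Q)=0$.
\item For $i\in I$, the images of $r_\nu,s$ are a basis of $N_{B_i}$ over $\Z/p_i^{k_i}$ for some $k_i\ge k$.
\item For $i\in I$, we have $N_B=0$ for every block $B\ne B_i$ of $\Lambda_{p_i}$ belonging to $\QQ\setminus I'$.
\end{enumerate}
Then for every $P'\sim_I\Psi(f_0)$ there exists $j\ge0$ with $\Psi(f_j)\sim_{I'}P'$.
\end{thm}

We need a standard equidistribution property of non-backtracking walks. For adjacent vertices $u',u$ of the $(p+1)$-regular tree, let $S_k(u',u)$ be the set of $p^k$ vertices at distance $k$ from $u$ and $k+1$ from $u'$. Colour the vertices with two colours so that adjacent vertices differ.

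\begin{lemma}\label{lem:tree}
Let $\Delta$ act on the $(p+1)$-regular tree preserving colours, with finite vertex stabilisers and finitely many orbits of vertices. Then, for all sufficiently large $k$, every set $S_k(u',u)$ meets every orbit of its own colour.
\end{lemma}

\begin{proof}
The adjacency operator $T$ acts on the finite-dimensional space of real $\Delta$-invariant functions on the vertices. It is self-adjoint when the orbit of $v$ has weight $1/|\Delta_v|$. By the maximum principle its eigenvalues satisfy $|\mu|\le p+1$, and the eigenspaces for $\pm(p+1)$ together span the functions which are constant on each colour.

Let $\sigma_k(\varphi)$ be the sum of $\varphi$ over $S_k(u',u)$. Then $\sigma_k(T\varphi)=\sigma_{k+1}(\varphi)+p\sigma_{k-1}(\varphi)$ for $k\ge1$. If $|\mu|<p+1$, both roots of $X^2-\mu X+p$ have absolute value less than $p$. So $p^{-k}\sigma_k(\varphi)\to0$ for each $\mu$-eigenfunction $\varphi$. This is uniform in $(u',u)$, since there are finitely many orbits of edges.

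Now let $\varphi$ be the indicator function of an orbit. Its orthogonal projection to the functions constant on each colour is positive on the colour of that orbit. Hence $\sigma_k(\varphi)>0$ whenever $k$ is large and $S_k(u',u)$ has that colour.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:move}]
We first choose $k$. For a locally free lattice $P\subseteq A$ and $i\in\QQ$, let $\Delta_i(P)$ be the group of $\gamma\in A_i^1$ such that $P\gamma$ agrees with $P$ away from the block $B_i$. As $A_i$ is totally definite, $A_i^1$ is discrete and cocompact in $\wh A_i^1$ \cite[Chapter III]{Vi80}. So $\Delta_i(P)$ is discrete and cocompact in $\SL_2(\Q_{p_i})$, and Lemma \ref{lem:tree} applies to its action on the tree of homothety classes of lattices in $\Q_{p_i}^2$. Up to conjugacy, $\Delta_i(P)$ depends only on the isomorphism class of $P$. There are finitely many such classes, so one $k$ serves for all $P$ and $i$.

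Next we compute $\Psi(f_j)$. Let $P=\Psi(f_0)$, $J=\ker(f_0)$ and $\pi=\prod_{i\in I}p_i$. By (b), $|G|es$ has finite order in $N$. So there is a positive multiple $C$ of $|G|^2$, prime to $\pi$, such that
\[ Ces=b_1r_1+\dots+b_{\nu-1}r_{\nu-1}\qquad\text{with } b_h=eb_h\in\Lambda[1/\pi]. \]
Let $j\ge0$ be a multiple of $C$, and put $g_j=(r_1,\dots,r_{\nu-1},r_\nu+jes)$. This tuple generates $M$. Indeed, it is congruent to $f_0$ mod $|G|$, while at primes not dividing $|G|$ we may use $eg_j=ef_j$ and $(1-e)g_j=(1-e)f_0$. By Lemma \ref{lem:approx}, $\Psi(f_j)\cong\Psi(g_j)$.

We have $g_j=f_0\theta$, where $\theta\in\GL_\nu(\Lambda[1/\pi])$ preserves the last coordinate and $(1-e)\theta=1-e$. By Lemma \ref{lem:compare}, $\Psi(g_j)$ is isomorphic to a lattice $L_j\subseteq P\otimes\Q$ which differs from $P$ only at blocks that lie over the $p_i$, $i\in I$, and belong to $\QQ$. By (b) and a dimension count, the last coordinate gives an isomorphism $e(J\otimes\Q)\to eA$. Extend it to an identification $P\otimes\Q=A$. At each of the blocks $B$ just mentioned,
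\[ (L_j)_B=\{\beta\in B:\beta(r_\nu+js)=0\text{ in }N_B\}, \]
and $P_B$ is given by the same formula with $j=0$. Both left ideals have quotient $N_B$. So $(L_j)_B=P_B\eta_B$ with $\det\eta_B=1$, and we may take $\eta_B=1$ if $N_B=0$. It follows from (d) that
\[ \Psi(f_j)\sim_{I'}L'_j, \]
where $L'_j$ agrees with $L_j$ at the blocks $B_i$, $i\in I$, and with $P$ elsewhere.

For $i\in I$, use (c) to identify $B_i$ with $M_2(\Z_{p_i})$ so that $N_{B_i}$ is the module of columns mod $p_i^{k_i}$, with standard basis $r_\nu,s$. Left $B_i$-lattices in $M_2(\Q_{p_i})$ correspond to lattices of row vectors, and $(L_j)_{B_i}$ corresponds to
\[ W_j=\{(w_1,w_2)\in\Z_{p_i}^2:w_1+jw_2\equiv0\bmod p_i^{k_i}\}. \]
As $j$ varies mod $p_i^{k_i}$, the classes $[W_j]$ make up the set $S_{k_i}([\Z_{p_i}\oplus p_i\Z_{p_i}],[\Z_{p_i}^2])$.

Finally, let $P'\sim_IP$. By strong approximation, we may assume that $P'$ agrees with $P$ away from the blocks $B_i$, $i\in I$, and corresponds at $B_i$ to $W_0\eta_i$ with $\eta_i\in\SL_2(\Q_{p_i})$. By the choice of $k$, there are $\gamma_i\in\Delta_i(P)$ and $j_i\in\Z$ with $[W_0\eta_i\gamma_i]=[W_{j_i}]$. These two lattices have the same covolume, so they are equal. Choose a multiple $j\ge0$ of $C$ with $j\equiv j_i$ mod $p_i^{k_i}$ for all $i\in I$. Then $L'_j=P'\prod_{i\in I}\gamma_i\cong P'$, as required.
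\end{proof}

Conditions (c) and (d) will be checked using the following lemma.

\begin{lemma}\label{lem:blocks}
Let $I\subseteq\QQ$ and $g,h\in G$. Suppose that in each $A_i$, $i\in I$, the elements $g,h$ generate the image of $G$ and satisfy $hgh^{-1}=g^{-1}$. Fix $i\in I$ and let $\zeta\in\Z_{p_i}$ be an eigenvalue of $g$ in $B_i$. Then $\zeta\not\equiv\pm1$ mod $p_i$. If $\lambda>1$ is rational and $\lambda\equiv\zeta$ mod $p_i^k$, then:
\begin{enumerate}[\normalfont(i)]
\item $B_i/B_i(g-\lambda)$ has basis $1,h$ over $\Z/p_i^{k_i}$ for some $k_i\ge k$.
\item $g-\lambda$ is a unit in every other block of $\Lambda_{p_i}$ belonging to $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each of these algebras the image of $G$ is non-abelian, so $g,h\ne\pm1$. Since $h^2$ is a root of unity in the totally real centre, $h^2=-1$. Each block of $\Lambda_{p_i}$ belonging to $I$ therefore has a basis in which
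\[ g=\begin{pmatrix}\omega&0\\0&\omega^{-1}\end{pmatrix},\qquad h=\begin{pmatrix}0&-1\\1&0\end{pmatrix} \]
for a root of unity $\omega\ne\pm1$, and the block is determined by $\{\omega^{\pm1}\}$. Distinct $|G|$-th roots of unity are distinct mod $p_i$, which gives the first claim and (ii). In $B_i$ take $\omega=\zeta$. Then $B_i/B_i(g-\lambda)$ is the module of first columns modulo $\zeta-\lambda\ne0$, which gives (i).
\end{proof}

\section{Quaternion groups and their extensions}\label{sec:quat}

Let $n\ge2$ and $d,b,c\ge1$ be pairwise coprime, with $bc$ odd, and with $n$ even if $bc>1$. Choose $\varepsilon$ with $\varepsilon\equiv1$ mod $b$ and $\varepsilon\equiv-1$ mod $c$. In this section,
\begin{equation}\label{eq:G}
G=\langle x,y,t\mid yxy^{-1}=x^{-1},\ x^n=y^{2d},\ t^{bc}=1,\ xtx^{-1}=t^{-1},\ yty^{-1}=t^\varepsilon\rangle.
\end{equation}
If $bc=1$, this is $Q_{4n}\times C_d$ for $d$ odd. For $d=2^{r-2}d'$ with $r\ge3$ and $d'$ odd, it is $D(2^r,n)\times C_{d'}$, where $D(2^r,n)=C_n\rtimes_{-1}C_{2^r}$. If $n=2a$, it is $Q(8a;b,c)\times C_d$.

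For integers $l\ge1$ and $m$, define
\[ \PP(l,m)=\langle x,y,t\mid yxy^{-1}=x^{-1},\ xt^lx^{-1}=t^{l+1},\ yt^{l+1}y^{-1}t^{lm}=x^ny^{-2d}\rangle. \]

\begin{prop}\label{prop:pres1}
Suppose $2l+1=bcq$ with $q$ prime to $bc$, and that $m\equiv\varepsilon$ mod $bc$ and $m\equiv0$ mod $q$. Then $\PP(l,m)$ presents $G$.
\end{prop}

\begin{proof}
The three relations hold in $G$. Conversely, assume them and put $t_1=yty^{-1}$ and $\rho=x^ny^{-2d}$. By the first relation, $x$ commutes with $\rho$. Conjugating the second relation by $y$ gives $xt_1^{l+1}x^{-1}=t_1^l$. So the third relation and its conjugate by $x$ read
\[ t_1^{l+1}t^{lm}=\rho=t_1^lt^{(l+1)m}. \]
Hence $t_1=t^m$ and $\rho=t_1^{2l+1}$. As $\rho$ is a power of $t$, we have $\rho^l=x\rho^lx^{-1}=\rho^{l+1}$, so $\rho=1$. Thus $t^{2l+1}=1$, and the second relation becomes $xtx^{-1}=t^{-1}$. Finally $t_1^{bc}=t^{mbc}=1$, so $t^{bc}=1$ and $t_1=t^\varepsilon$.
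\end{proof}

Let $I$ be the set of $i\in\QQ$ for which $t$ has trivial image in $A_i$.

\begin{lemma}\label{lem:factors}
For $i\in\QQ$, we have $x\ne\pm1$ and $y^2=-1$ in $A_i$. If $i\notin I$, then also $x^2=-1$. In particular, $I=\QQ$ if $bc=1$ or $4\mid n$.
\end{lemma}

\begin{proof}
Embed $A_i$ in $\H$. If $x=\pm1$, then $t=1$ and the image of $G$ is abelian, which is impossible. A unit quaternion which inverts a non-real unit quaternion has square $-1$. So $y^2=-1$, and $x^2=-1$ if $t\ne1$. In the latter case $bc>1$ and $d$ is odd, so $x^n=y^{2d}=-1$ and $n\equiv2$ mod $4$.
\end{proof}

\begin{thm}\label{thm:family1}
There exist $l,m_0$ as in Proposition \ref{prop:pres1} such that every $P'\sim_I\Psi(\PP(l,m_0))$ is isomorphic to $\Psi(\PP(l,m))$ for some $m\equiv m_0$ mod $2l+1$. In particular, $G$ has the {\normalfont D2} property if $bc=1$ or $4\mid n$.
\end{thm}

\begin{proof}
Lemma \ref{lem:blocks} applies to $I$ with $(g,h)=(x,y)$. For $i\in I$, let $\zeta_i$ be an eigenvalue of $x$ in $B_i$. With $k$ as in Theorem \ref{thm:move}, choose $l\ge1$ such that
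\[ 2l+1\equiv bc \bmod (bc)^2,\qquad l(\zeta_i-1)\equiv1\bmod p_i^k\quad(i\in I). \]
Then $l$, $l+1$ and $2l+1$ are prime to these $p_i$, and $\lambda=(l+1)/l\equiv\zeta_i$ mod $p_i^k$. Choose $m_0$ as in Proposition \ref{prop:pres1}. Let $r_1,r_2,r_3\in M$ be the classes of the relators of $\PP(l,m_0)$, and let $s$ be the class of $t^{l(2l+1)}$. Then $f_j=(r_1,r_2,r_3+js)$ is the tuple of $\PP(l,m_0+j(2l+1))$. So condition (a) of Theorem \ref{thm:move} holds.

To compute $N=M/(\Lambda r_1+\Lambda r_2)$, let $\Gamma$ be defined by the first two relations and let $V$ be an $\OO_i$ module, $i\in\QQ$. Since $x-1$ is a unit of $\OO_i$, each class in $H^1(\Gamma;V)$ contains exactly one derivation $\delta$ with $\delta(x)=0$. The first relation then says that $\delta(y)=0$, and the second that $x\delta(t^l)=\delta(t^{l+1})$.

If $i\notin I$, write $\delta(t)=(t-1)v$. The last equation becomes $(t^{l+1}-1)(x-1)v=0$. As $l+1$ is prime to $bc$, this forces $v=0$. If $i\in I$, it becomes $(lx-l-1)\delta(t)=0$. By Lemma \ref{lem:der},
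\[ \OO_i\otimes_\Lambda N\cong\begin{cases}\OO_i/\OO_i(lx-l-1)&\text{if }i\in I,\\0&\text{if }i\in\QQ\setminus I.\end{cases} \]
In the first case, $r_3$ maps to $(l+1)y+lm_0$ and $s$ maps to $l(2l+1)$.

Condition (b) holds because $\lambda$ is not a root of unity. Lemma \ref{lem:blocks} gives (c), and (d) with $I'=\emptyset$. The first claim now follows from Theorem \ref{thm:move}. If $bc=1$ or $4\mid n$, then $I=\QQ$, so by Lemma \ref{lem:sim} every rank one module in $[P_G]$ is obtained.
\end{proof}

Taking $d=b=c=1$ and applying Theorem \ref{thm:Psi} proves Corollary \ref{cor:B}.

\section{The groups $Q(8a;b,1)$}\label{sec:two}

In this section $G=Q(8a;b,1)\times C_d$, where $a,b,d$ are odd and pairwise coprime and $a,b>1$. We will prove the following.

\begin{thm}\label{thm:family2}
$G$ has the {\normalfont D2} property.
\end{thm}

Here both quotients $Q_{8a}$ and $Q_{8b}$ contribute to $\QQ$, and Theorem \ref{thm:family1} controls only one of them. We therefore construct a family with two parameters and apply Theorem \ref{thm:move} twice.

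\subsection{A presentation for $G$}
The following bound will be used again in Section \ref{sec:final}.

\begin{lemma}\label{lem:central}
Let $z$ be central in a group $\Gamma$ with $\Gamma^{\ab}$ finite. Suppose $\bar\Gamma=\Gamma/\langle z\rangle$ is finite, its odd Sylow subgroups are cyclic, and its Sylow $2$-subgroup is dihedral of order $4$ or $8$. Then $|\Gamma|\le2\,|\bar\Gamma|\,|\Gamma^{\ab}|/|\bar\Gamma^{\ab}|$.
\end{lemma}

\begin{proof}
The hypothesis on Sylow subgroups gives $|H_2(\bar\Gamma)|\le2$. Now use the exact sequence $H_2(\bar\Gamma)\to\langle z\rangle\to\Gamma^{\ab}\to\bar\Gamma^{\ab}\to0$.
\end{proof}

Choose integers $u,v$ with $bu+av=ab+d$. They have the same parity, so after replacing $(u,v)$ by $(u+a,v-b)$ if necessary, both are odd. Then $u$ is prime to $2a$ and $v$ is prime to $2b$. Let $x_0,y_0,t_0$ be the generators \eqref{eq:G} of $Q(8a;b,1)$.

\begin{lemma}\label{lem:base}
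$G\cong\langle x,y,w\mid y^2=w^a,\ x^2=w^b,\ (x^uy^v)^2=w^{ab}\rangle$. In $Q(8a;b,1)$, the images of $x$ and $y$ generate $\langle x_0\rangle\cong C_{4a}$ and $\langle y_0,t_0\rangle\cong C_{4b}$ respectively.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the presented group. Then $\Gamma^{\ab}\cong C_2^2\times C_d$, with $w$ generating $C_d$. Send $w$ to a generator of $\langle x_0^2,t_0\rangle\cong C_{2ab}$. Send $x$ and $y$ to square roots of $w^b$ and $w^a$ in $\langle x_0\rangle$ and $\langle y_0,t_0\rangle$. Then $x^uy^v$ inverts $w$ and has order $4$ in the quotient $Q_8$, so its square is the involution $w^{ab}$. Thus $\Gamma$ maps onto $Q(8a;b,1)$, and hence onto $G$.

The element $z=w^{ab}=x^{2a}=y^{2b}$ is central. The group $\bar\Gamma=\Gamma/\langle z\rangle$ is generated by $X=x^u$ and $Y=y^v$. Here $X^2$ and $Y^2$ generate $\langle w\rangle$, have orders dividing $a$ and $b$, and $(XY)^2=1$. Since $YXY^{-1}=X^{-1}Y^{-2}$, the subgroup $\langle X,Y^2\rangle$ is normal of index at most two, and it centralises $X^2$. So the normal closure $K_a$ of $X^2$ is abelian of exponent dividing $a$. Likewise the normal closure $K_b$ of $Y^2$ is abelian of exponent dividing $b$. Now $YX^2Y^{-1}X^2\in K_a\cap K_b=1$, so $Y$ inverts $X^2$. Similarly $X$ inverts $Y^2$. Hence $\langle w\rangle$ is normal in $\bar\Gamma$ with quotient $C_2^2$. By Lemma \ref{lem:central}, $|\Gamma|\le8abd=|G|$.
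\end{proof}

In $G$, the central element $z=x^{2a}$ has order $2d$. Put $\Sigma=1+z+\dots+z^{2d-1}\in\Lambda$.

\subsection{A family with two parameters}
Add a generator $t$ which maps to $1\in G$. The relation module becomes $M=M_0\oplus\Lambda\tau$, where $M_0$ is the relation module on $x,y,w$ and $\tau$ is the class of $t$. Let $f(l,m)=(r_1,r_2,r_3,r_4)$, where square brackets denote classes in $M_0$ and
\begin{align*}
r_1&=(lx-l-1)\tau, \qquad r_2=[y^2w^{-a}],\qquad r_3=[x^2w^{-b}]+\Sigma\tau,\\
r_4&=[(x^uy^v)^2w^{-ab}]+x^u\bigl(a\Sigma+(2d-\Sigma)(y^v-m)\bigr)\tau.
\end{align*}
Call $(l,m)$ \emph{admissible} if $l$ is a positive multiple of $|G|$, $m>1$, and $(l+1)^{2d}-l^{2d}$ is prime to $m^{2d}-1$.

\begin{prop}\label{prop:pres2}
If $(l,m)$ is admissible, then $f(l,m)$ generates $M$, and its algebraic $2$-complex is isomorphic to that of a balanced presentation of $G$.
\end{prop}

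\begin{proof}
Put $\lambda=(l+1)/l$ and $\kappa=\lambda^{2a}$, and define
\[ D_0=(l+1)^{2a}-l^{2a},\qquad D=(l+1)^{4ad}-l^{4ad},\qquad D_1=D/D_0>1. \]
Then $D$ is prime to $l(l+1)$, and so to $2ad$. The sum $1+\kappa+\dots+\kappa^{2d-1}=D_1/l^{2a(2d-1)}$ is $2d$ mod $D_0$ and $0$ mod $D_1$. In particular, $D_0$ and $D_1$ are coprime. Choose integers $m_1,m_2,m_3$, all divisible by $(l(l+1))^{2a+|u|}$, such that
\begin{equation}\label{eq:cong}
(m_1,m_2,m_3)\equiv\begin{cases}2d\,(1,a,0)&\bmod D_0,\\ 2d\,(0,-m,1)&\bmod D_1.\end{cases}
\end{equation}
Define integers
\begin{align*}
m_1'&=(1+\lambda^2+\dots+\lambda^{2a-2})m_1, & \mu_2&=(\kappa-1)m_2+(\lambda^{-u}-1)m_1',\\
\mu&=\lambda^um_2-m_3, & \mu_3&=(\kappa-1)m_3+(1-\lambda^u)m_1'.
\end{align*}
By \eqref{eq:cong}, $\mu_3$ is prime to $D_1$, and so non-zero, while $\mu$ is prime to $D_0$. Since $\mu_3$ does not involve $m_2$, we may also choose $m_2$ so that $\mu$ is not divisible by any prime which divides $\mu_3$ but not $l(l+1)D$. Thus
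\begin{equation}\label{eq:gcd}
\text{every common prime factor of $\mu$ and $\mu_3$ divides $l(l+1)$.}
\end{equation}

Let $\Gamma$ be the group with generators $x,y,w,t$ and relations
\[ xt^lx^{-1}=t^{l+1},\quad y^2=w^a,\quad t^{m_1}x^2=w^b,\quad x^ut^{m_2}y^vt^{m_3}x^uy^v=w^{ab}. \]
In $M/\Lambda r_1$ we have $D\tau=0$ and $x\tau=\lambda\tau$, so $\Sigma\tau=(1+\kappa+\dots+\kappa^{2d-1})\tau$. By \eqref{eq:cong}, the classes of these four relators are therefore obtained from $f(l,m)$ by adding multiples of $r_1$ to $r_3$ and $r_4$. By Lemma \ref{lem:base}, it remains to show that $t=1$ in $\Gamma$.

\emph{Step 1: $t$ has finite order.} The divisibility of the $m_i$ allows us to use the rule $xt^rx^{-1}=t^{\lambda r}$ in the following calculations. In $\Gamma$, put
\[ z=w^{ab}=y^{2b}=t^{m_1'}x^{2a},\qquad g_2=x^ut^{m_2},\qquad g_3=t^{m_3}x^u. \]
As $v$ is prime to $2b$ and $a$ is prime to $b$, the elements $t,x,y^v$ generate $\Gamma$. We have $zg_2z^{-1}=g_2t^{\mu_2}$ and $zg_3z^{-1}=t^{\mu_3}g_3$. By the last relation, $g_2y^vg_3=zy^{-v}$ commutes with $z$. Therefore
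\begin{equation}\label{eq:comm}
y^vt^{\mu_3}y^{-v}=t^{-\mu_2}.
\end{equation}
Suppose $t$ has infinite order. The elements $g$ such that $gt^rg^{-1}=t^{r'}$ for some $r,r'\ne0$ form a subgroup, on which $g\mapsto\log|r'/r|$ is a homomorphism to $\R$. This subgroup contains $t,x,y^v$, so it is $\Gamma$. But $x\mapsto\log\lambda\ne0$, whereas $\Gamma^{\ab}\cong G^{\ab}$ is finite. So $t$ has finite order.

\emph{Step 2: $\langle t\rangle$ is normal.} Since $t^l$ and $t^{l+1}$ have the same order, the order of $t$ is prime to $l(l+1)$, and $x$ normalises $\langle t\rangle$. By \eqref{eq:comm}, $t^{\mu_2}$ and $t^{\mu_3}$ generate the same subgroup $T$ of $\langle t\rangle$, and $T$ is normal in $\Gamma$.

Work in $\Gamma/T$. There $z$ commutes with $g_2$ and $g_3$, and so with $g_2g_3^{-1}=t^\mu$. By \eqref{eq:gcd}, $t^\mu$ generates $\langle t\rangle$, so $z$ commutes with $t$. Hence $t^{D_0}=1$, which gives $t^{m_3}=1$ and $\langle t^{m_2}\rangle=\langle t\rangle$. Now $z$ commutes with $g_3=x^u$ and with $x^2=t^{-m_1}w^b$, so it is central. The last relation reads
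\[ (x^ut^{m_2}x^{-u})(x^uy^v)^2=z, \]
so $x^uy^v$ commutes with a generator of $\langle t\rangle$. Thus $\langle t\rangle$ is normal in $\Gamma/T$, and hence in $\Gamma$.

\emph{Step 3: $t=1$.} If not, pass to a quotient of $\Gamma$ in which $t$ has prime order $p$. Then $G=\Gamma/\langle t\rangle$ acts on $\langle t\rangle$ by a character $\chi:G\to(\Z/p)^\times$ with $\chi(x)=\lambda$. As $G^{\ab}$ has exponent $2d$, we have $\chi^{2d}=1$. So $p$ divides $(l+1)^{2d}-l^{2d}$, and hence $D$.

If $p\mid D_1$, then \eqref{eq:cong} and \eqref{eq:comm} give $\chi(y^v)=m$. So $p\mid m^{2d}-1$, contrary to admissibility.

If $p\mid D_0$, then $\lambda^{2a}\equiv\lambda^{2d}\equiv1$ and $\lambda\not\equiv1$ mod $p$, so $\lambda\equiv-1$. Hence $z=t^{2ad}x^{2a}$ commutes with $t$, and $h=x^uy^v$ satisfies $hzh^{-1}=t^{-4ad}z$. The last relation says that $h^2=t^{2ad}z$, so $\chi(h)=\pm1$. Conjugating this relation by $h$ gives $\pm2ad-4ad\equiv2ad$ mod $p$. This is impossible since $p\nmid2ad$.
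\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family2}]
In each $A_i$, $i\in\QQ$, the central subgroup $C_d$ has trivial image, and $z=-1$ by Lemma \ref{lem:factors}. Write $\QQ=I_1\sqcup I_2$, where $i\in I_1$ if $t_0=1$ in $A_i$. The elements $x,y^v$ generate $G$, and Lemmas \ref{lem:factors} and \ref{lem:base} give the following in $A_i$.
\begin{itemize}
\item If $i\in I_1$, then $y^v$ has order $4$ and inverts $x$, whose order is divisible by $4$.
\item If $i\in I_2$, then $x$ inverts $y^v$, whose order is divisible by $4$ and greater than $4$.
\end{itemize}
So Lemma \ref{lem:blocks} applies to $I_1$ with $(g,h)=(x,y^v)$, and to $I_2$ with $(g,h)=(y^v,x)$. In either case let $\zeta_i$ be an eigenvalue of $g$ in $B_i$. Note that $\zeta_i^{2d}\not\equiv1$ mod $p_i$.

The group $\langle x,y,w\mid y^2=w^a,\ x^2=w^b\rangle$ has a central element acting as $-1$ on every $\OO_i$ module $V$, so its first cohomology with coefficients in $V$ vanishes. By Lemma \ref{lem:der}, these two relators generate $\OO_i\otimes M_0$. Also $\Sigma=0$ in $\OO_i$. Hence, for $i\in\QQ$,
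\begin{equation}\label{eq:N}
\begin{gathered}
\OO_i\otimes_\Lambda M/(\Lambda r_2+\Lambda r_3)\cong\OO_i,\\
\tau\mapsto1,\qquad r_1\mapsto lx-l-1,\qquad r_4\mapsto2dx^u(y^v-m).
\end{gathered}
\end{equation}

Let $k$ be as in Theorem \ref{thm:move}. Choose a positive multiple $l_0$ of $|G|\prod_{i\in I_2}p_i$ with $l_0(\zeta_i-1)\equiv1$ mod $p_i^k$ for $i\in I_1$. Then $L=(l_0+1)^{2d}-l_0^{2d}$ is prime to every $p_i$. Choose a multiple $m_0>1$ of $L$ with $m_0\equiv\zeta_i$ mod $p_i^k$ for $i\in I_2$. Then $(l_0,m_0)$ is admissible; put $P=\Psi(f(l_0,m_0))$. Let $P'\in[P_G]$ have rank one. By Lemma \ref{lem:sim}, $P'\cong P\eta$ with $\eta\in\wh A^1$. Separating off the components of $\eta$ at $I_2$ gives a module $P''$ with $P\sim_{I_1}P''\sim_{I_2}P'$.

First we vary $m$. Let $C_1=L\prod_{i\in I_2}p_i^k$. The pairs $(l_0,m_0+jC_1)$, $j\ge0$, are admissible, and their tuples differ only in $r_4$, by multiples of $s=-C_1x^u(2d-\Sigma)\tau$. We apply Theorem \ref{thm:move} with $(I,I')=(I_1,I_2)$. Condition (a) is Proposition \ref{prop:pres2}. By \eqref{eq:N}, $\OO_i\otimes N=\OO_i/\OO_i(l_0x-l_0-1)$, which gives (b). Here $r_4$ and $s$ map to $2dx^u(y^v-m_0)$ and $-2dC_1x^u$, so Lemma \ref{lem:blocks} gives (c) and (d). We obtain $m=m_0+jC_1$ with
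\[ \Psi(f(l_0,m))\sim_{I_2}P''\sim_{I_2}P'. \]

Now we vary $l$. Let $C_2=|G|(m^{2d}-1)$, which is prime to $p_i$ for $i\in I_2$. The pairs $(l_0+jC_2,m)$, $j\ge0$, are admissible, and their tuples differ only in $r_1$, by multiples of $s=C_2(x-1)\tau$. List $r_1$ last and apply Theorem \ref{thm:move} with $(I,I')=(I_2,\emptyset)$. This time $\OO_i\otimes N=\OO_i/\OO_i(y^v-m)$, and $r_1$ and $s$ map to $l_0(x-1)-1$ and $C_2(x-1)$. Conditions (a)--(c) follow as before, as does (d) for blocks belonging to $I_2$. For blocks belonging to $I_1$, condition (d) holds because $y^v$ has order $4$ there, while $m\equiv\zeta_i$ has order greater than $4$ mod $p_i$. So $\Psi(f(l,m))\cong P'$ for some admissible $(l,m)$. By Proposition \ref{prop:pres2}, $P'$ comes from a balanced presentation.
\end{proof}

\section{Balanced presentations and the D2 property}\label{sec:final}

The groups with $4$-periodic cohomology are the products of a cyclic group of coprime order with one of the following (see \cite{Mi57} and \cite[Section 6]{Ni19}).
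\begin{enumerate}[\normalfont(i)]
\item $C_n$, $D_{4n+2}$, $\wt T$, $\wt O$, $\wt I$ or $P'_{8\cdot3^n}$.
\item $P''_{48n}$ for $n\ge3$ odd.
\item $Q_{4n}$, $D(2^r,n)$ or $Q(8a;b,c)$.
\end{enumerate}
The groups of type (i) have balanced presentations and the D2 property \cite[Proposition 8.2, Theorem 8.4]{Ni19}. The groups of type (iii) are those of Section \ref{sec:quat}. For $Q(8a;b,c)\times C_d$, balanced presentations were previously known when $c=1$ \cite{Ne89}, \cite[Proposition 8.3]{Ni19}.

It remains to treat type (ii). The group $P''_{48n}$ is the extension of $\wt O$ by $C_n$ with cyclic Sylow $3$-subgroup in which $\wt O/\wt T$ acts by inversion. Equivalently, it is the fibre product $\wt O\times_{S_3}D_{6n}$, where $D_{6n}$ is dihedral of order $6n$.

\begin{prop}\label{prop:P}
Let $n=2l+1\ge3$, let $d$ be prime to $6n$, and choose $q$ with $4q-3=\pm d$. Writing $t$ for the word $(g^{-1}h)^3$, we have
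\[ P''_{48n}\times C_d\cong\langle g,h\mid g^2=h^4,\ gt^lg^{-1}=t^{l+1}g^{2q}\rangle. \]
\end{prop}

\begin{proof}
Let $\Gamma$ be the presented group. Its abelianisation is cyclic of order $2d$. Choose $g_0,h_0\in\wt O$ lifting a transposition and a $4$-cycle in $S_4$ whose product is a $3$-cycle. Choose reflections $\sigma_1,\sigma_2\in D_{6n}$ with the same images in $S_3$ as $g_0,h_0$, and with $\sigma_1\sigma_2$ of order $3n$. Then $g=(g_0,\sigma_1)$ and $h=(h_0,\sigma_2)$ generate $P''_{48n}$, and $g^2=h^4=(-1,1)$. Moreover $gt^lg^{-1}t^{-l-1}=t^{-n}=(\pm1,1)$, and this sign changes when $h_0$ is replaced by $-h_0$. So both relations hold for one choice of $h_0$, and $\Gamma$ maps onto $P''_{48n}\times C_d$.

The element $z=g^2=h^4$ is central in $\Gamma$. Modulo $z$, conjugation by $g$ interchanges $t^l$ and $t^{l+1}$, so $gtg^{-1}=t^{-1}$ and $t^n=1$. Since $g^{-1}h$ commutes with $t$, the subgroup $\langle t\rangle$ is normal in $\Gamma/\langle z\rangle$. The quotient is $\langle g,h\mid g^2,h^4,(g^{-1}h)^3\rangle\cong S_4$. Hence $\Gamma/\langle z\rangle\cong P''_{48n}/\{\pm1\}$, and Lemma \ref{lem:central} gives $|\Gamma|\le48nd$.
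\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Type (i) was noted above. A group of type (ii) has $m_{\H}(G)\le2$ \cite[Theorem 6.10]{Ni19} and, by Proposition \ref{prop:P}, a balanced presentation. These two facts imply the D2 property \cite[Corollary B]{Ni19}.

In type (iii), Theorem \ref{thm:family1} covers everything but $Q(8a;b,c)\times C_d$ with $a$ odd. As $G$ is not exceptional, we may permute $a,b,c$ so that $a\ge b\ge c=1$. If $b=1$, then $G=Q_{8a}\times C_d$ and Theorem \ref{thm:family1} applies again. Otherwise Theorem \ref{thm:family2} applies. The last assertion follows from Theorem \ref{thm:Psi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Part (i) follows from the list above and Propositions \ref{prop:pres1} and \ref{prop:P}. If $G$ is not exceptional, part (ii) follows from Theorem \ref{thm:A} and the corresponding statement for D2 complexes \cite[Theorem A]{Ni19}.

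Let $G=Q(8a;b,c)\times C_d$ be exceptional. By symmetry we may assume that $a\ge7$. Then $G$ maps onto $H=Q_{8a}$, so $m_{\H}(G)\ge m_{\H}(H)=a>2$. We must therefore find two balanced presentations with different values of $\Psi$. Let $I$ and $P=\Psi(\PP(l,m_0))$ be as in Theorem \ref{thm:family1}. The $A_i$ with $i\in I$ are exactly the totally definite quaternion factors of $\Q H$. Let $\bar P$ be the image of $P$ in $\Q H$.

Swan showed that cancellation fails in every stable class of projective $\Z Q_{4n}$ modules when $n\ge7$ (\cite[Theorem I]{Sw83}; see \cite[Lemma 7.6]{Ni19}). Since it can fail only in rank one, Lemma \ref{lem:sim} gives $\eta\in\wh{\Q H}{}^1$ with $\bar P\eta\not\cong\bar P$. Regard $\eta$ as an element of $\wh A^1$, trivial on the other factors. Then $P\eta\sim_IP$, and $P\eta\not\cong P$ because their images in $\Q H$ are not isomorphic. By Theorem \ref{thm:family1}, both come from balanced presentations.
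\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Let $X$ be such a complex. Then $\wt X\simeq S^3$, so $\pi_1(X)$ has $4$-periodic cohomology. By \cite[Theorem 2.4]{Wa67}, $X\simeq K\cup e^3$ for a finite D2 complex $K$ with the same fundamental group. By Theorem \ref{thm:A}, $K$ can be replaced by a finite $2$-complex.
\end{proof}

An exceptional group has three maximal quaternion quotients, and our families control at most two at once. This leaves one case of the D2 problem for groups with $4$-periodic cohomology.

\begin{question}
Do the exceptional groups have the D2 property? In particular, does $Q(24;7,5)$?
\end{question}

\end{document}
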